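\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Confdim}{\operatorname{Confdim}}
\newcommand{\Homeo}{\operatorname{Homeo}}

\begin{document}
\title{Integrable measure equivalence and the boundaries of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that integrably measure equivalent hyperbolic groups have homeomorphic Gromov boundaries of equal conformal dimension. In fact, almost every map between the two groups defined by an integrable coupling extends continuously to the boundary. It follows that any finitely generated group integrably measure equivalent to a non-elementary hyperbolic group acts on its boundary as a convergence group. We also show that cobounded $(L^p,L^\infty)$ couplings preserve hyperbolicity once $p>1$ exceeds the conformal dimension, which is sharp for real hyperbolic lattices.
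\end{abstract}

\tableofcontents

\section{Introduction}

Gromov proposed measure equivalence (ME) in \cite{Gro93} as an ergodic-theoretic analogue of quasi-isometry. The two relations treat hyperbolic groups very differently. A quasi-isometry extends to a homeomorphism of Gromov boundaries, and much of the geometric theory rests on this fact. By contrast, the ME class of the free group $\F_2$ contains hyperbolic groups with infinitely many different boundaries \cite{Gab05}.

Bader, Furman and Sauer \cite{BFS13b} recovered some geometry by asking that the cocycles of the coupling be integrable. The resulting relation is called {\bf integrable measure equivalence} (IME). They proved IME rigidity for surface groups and for lattices in $SO(n,1)$, $n\ge 3$. Along the way they showed that integrable self-couplings of a surface group are realized by homeomorphisms of the circle. Their arguments use the Euler class and the volume class. They also showed that the dimension of a closed negatively curved manifold is an IME invariant of its fundamental group \cite{BFS13a}. In another direction, Bowen \cite{Bow17} proved that integrable orbit equivalences extend to the spaces of ends. For a free group the space of ends is the Gromov boundary, but for a one-ended group it is a point. These results leave open whether the Gromov boundary is an IME invariant of hyperbolic groups.

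We show that it is, with no further hypothesis on the groups or on the coupling. We also answer questions of Das \cite{Das} and of Delabie, Koivisto, Le Ma\^itre and Tessera \cite{DKLT}. Precise statements follow.

\subsection{Integrable couplings}

Let $\Gamma,\Lambda$ be groups with finite symmetric generating sets $S_\Gamma,S_\Lambda$ and word lengths $|\cdot|$. A {\bf coupling} of $\Gamma$ and $\Lambda$ is a nonzero standard $\sigma$-finite measure space $(\Omega,m)$ with commuting measure-preserving actions of the two groups, having fundamental domains $X_\Gamma,X_\Lambda$ of finite measure. Each $\omega\in\Omega$ determines maps $f_\omega:\Lambda\to\Gamma$ and $g_\omega:\Gamma\to\Lambda$ by
$$\lambda^{-1}\omega\in f_\omega(\lambda)X_\Gamma,\qquad \gamma^{-1}\omega\in g_\omega(\gamma)X_\Lambda .$$
They satisfy $f_{\gamma\lambda\omega}(\lambda a)=\gamma f_\omega(a)$ and $g_{\gamma\lambda\omega}(\gamma v)=\lambda g_\omega(v)$. For $\omega\in X_\Gamma$ we have $f_\omega(\lambda)=\alpha(\lambda^{-1},\omega)^{-1}$, where $\alpha$ is the usual cocycle.

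\begin{defn}
We say that $f$ is $L^p$ if $\omega\mapsto|f_\omega(s)|$ belongs to $L^p(X_\Gamma)$ for all $s\in S_\Lambda$. Likewise, $g$ is $L^p$ if $\omega\mapsto|g_\omega(s)|$ belongs to $L^p(X_\Lambda)$ for all $s\in S_\Gamma$. These conditions do not depend on the generating sets. The coupling is {\bf integrable} if $f$ and $g$ are both $L^1$, and then the groups are called IME.
\end{defn}

The main theorem is the following.

\begin{thm}\label{thm:main}
If two hyperbolic groups are IME, then their Gromov boundaries are homeomorphic.
\end{thm}

The homeomorphisms come from the coupling: almost every $f_\omega$ extends to one (Theorem \ref{thm:extend}). The exponent $1$ cannot be lowered, since a surface group and a free group have a coupling in which $f$ is $L^\infty$ and $g$ is $L^p$ for all $p<1$ (see \cite[Theorem 3.6]{Sha00} and \cite{DKLT}).

So anything that can be read from the topology of the boundary is an IME invariant of hyperbolic groups. This includes the JSJ tree of a one-ended group \cite{Bow98} and the cohomological dimension of a torsion-free group \cite{BM91}. For example, glue $k\ge 3$ one-holed tori along their boundary circle and let $\Gamma_k$ be the fundamental group. Every $\Gamma_k$ is one-ended, hyperbolic and ME to $\F_2$ \cite{Gab05}. No two of them are IME, because $k$ is the largest number of components into which two points can cut $\partial\Gamma_k$.

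\subsection{Conformal dimension}

The (Ahlfors regular) {\bf conformal dimension} $\Confdim\partial\Gamma$ of a non-elementary hyperbolic group is the infimum of those $Q$ for which a visual metric on $\partial\Gamma$ is quasisymmetric to an Ahlfors $Q$-regular metric. Das \cite{Das} proved that it is preserved by $L^q$ couplings when both boundaries have the combinatorial Loewner property and $q$ exceeds both dimensions. He asked whether this holds for all hyperbolic groups \cite[Question 2]{Das}. It does, and $q=1$ is enough.

\begin{thm}\label{thm:confdim}
Non-elementary hyperbolic groups that are IME have boundaries of the same conformal dimension.
\end{thm}

\subsection{Groups that are not assumed hyperbolic}

Hyperbolicity itself is not an IME invariant: for $n\ge3$, uniform and non-uniform lattices in $SO(n,1)$ are IME \cite{Sha00}. In that example both groups still act on the same sphere, and this is a general phenomenon. Recall that a {\bf convergence action} on a compact metrizable space is an action by homeomorphisms which is properly discontinuous on the space of triples of distinct points.

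\begin{thm}\label{thm:convergence}
Let $\Gamma$ be a non-elementary hyperbolic group. Every finitely generated group IME to $\Gamma$ has a minimal convergence action on $\partial\Gamma$.
\end{thm}

A coupling is {\bf cobounded} if finitely many $\Lambda$-translates of $X_\Lambda$ cover $X_\Gamma$. It is proved in \cite{DKLT} that if $\Gamma$ is hyperbolic, the coupling is cobounded, $f$ is $L^\infty$ and $g$ is $L^p$ for large $p$, then $\Lambda$ is hyperbolic. The value given there is $p=108\delta h+2$, where $\delta$ and $h$ are the hyperbolicity constant and volume entropy of a Cayley graph of $\Gamma$. For uniform versus non-uniform lattices in $SO(n,1)$, Shalom's coupling has these properties for every $p<n-1$, and \cite{DKLT} asks whether $n-1$ is the true threshold. The next theorem shows that it is for all $n\ge3$, since the round sphere $S^{n-1}$ has conformal dimension $n-1$.

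\begin{thm}\label{thm:threshold}
Let $\Gamma$ be a non-elementary hyperbolic group and $\Lambda$ a finitely generated group. Suppose they have a cobounded coupling in which $f$ is $L^\infty$ and $g$ is $L^p$ for some $p>\max\{1,\Confdim\partial\Gamma\}$. Then $\Lambda$ is hyperbolic.
\end{thm}

The starting point of this paper is an idea from \cite{Bow17}. Join the images of adjacent vertices by geodesics, which Bowen calls flights. Mass transport shows that only finitely many flights pass over a given vertex. In a tree this already gives continuity at infinity. In a one-ended group it does not, because a path can go around a vertex. The additional steps are Lemmas \ref{lem:null} and \ref{lem:displacement}, which control compositions of $f$ and $g$ although these need not be integrable, and the covering argument of Proposition \ref{prop:continuity}. Lemma \ref{lem:chi} is an elementary substitute for Mineyev's bicombing \cite{Min01}, and Lemma \ref{lem:null} was suggested by the linear bound for volumes of convex hulls in \cite{BE12}. The passage to Theorem \ref{thm:convergence} follows Furman's method \cite{Fur99,BFS13b}.

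Whether IME hyperbolic groups are always quasi-isometric is not decided here.

\section{Preliminaries}

Let $G$ be a finitely generated group. We write $d$ for the word metric, $B(a,r)$ for closed balls and
$$(a|b)_w=\tfrac12\bigl(d(w,a)+d(w,b)-d(a,b)\bigr).$$
A subset of $G$ is connected if it spans a connected subgraph of the Cayley graph. For each ordered pair we fix a geodesic $[a,b]$, regarded as a set of vertices, in such a way that $c[a,b]=[ca,cb]$.

Suppose $G$ is hyperbolic and let $\bar G=G\cup\partial G$. For every small $\eps>0$ there is a metric $\rho$ on $\bar G$, inducing its topology, and a constant $C_0\ge1$ with the following property (see \cite[III.H.3]{BH99} and \cite[\S5]{Vai05}). Put $\rho_w(a,b)=\rho(w^{-1}a,w^{-1}b)$. Then for $w\in G$ and distinct $a,b\in G$,
\begin{equation}\label{eq:visual}
C_0^{-1}e^{-\eps t}\le\rho_w(a,b)\le C_0e^{-\eps t},
\end{equation}
where $t$ may be taken to be either $(a|b)_w$ or the distance from $w$ to any geodesic joining $a$ and $b$. In particular each $\rho_w$ is bi-Lipschitz equivalent to $\rho$. When there are two hyperbolic groups we use the same $\eps$ and $C_0$ for both. Diameters refer to $\rho$ unless stated otherwise.

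\begin{defn}
A family $(A_i)_{i\in I}$ of subsets of $G$ is {\bf null} if for each $\eta>0$ only finitely many indices $i$ satisfy $\diam A_i>\eta$.
\end{defn}

We need a smoothed indicator function of a geodesic. Let $\psi(t)=\min\{1,(2C_0t-1)_+\}$ and define functions on $G$ by
$$\chi_{a,b}(w)=\psi(\rho_w(a,b)),\qquad \Delta_{a,b,c}=(\chi_{a,c}-\chi_{a,b}-\chi_{b,c})_+ .$$
Both are equivariant. Also $\chi_{a,b}=\chi_{b,a}$, $\chi_{a,a}=0$ and
\begin{equation}\label{eq:triangle}
\chi_{a,c}\le\chi_{a,b}+\chi_{b,c}+\Delta_{a,b,c}.
\end{equation}

\begin{lem}\label{lem:chi}
There are constants $R,C_1$ such that the following hold.
\begin{enumerate}
\item $\chi_{a,b}$ vanishes outside the $R$-neighborhood of $[a,b]$. If $a\ne b$ then it equals $1$ on $[a,b]$.
\item For each $\eta>0$ there is a finite set $F\subset G$ such that $\rho(a,b)>\eta$ implies $\chi_{a,b}(w)=1$ for some $w\in F$. For each $w\in G$ there is $\eta>0$ such that $\chi_{a,b}(w)\neq0$ implies $\rho(a,b)>\eta$.
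\item $\|\Delta_{a,b,c}\|_1\le C_1$ for all $a,b,c\in G$.
\end{enumerate}
\end{lem}

\begin{proof}
The first two items are immediate from (\ref{eq:visual}). The function $\psi$ is nondecreasing and $2C_0$-Lipschitz. So $\chi_{a,c}(w)\le\chi_{a,b}(w)+2C_0\rho_w(b,c)$, and the same holds with $a$ and $c$ exchanged. Since Gromov products are nonnegative,
$$\Delta_{a,b,c}(w)\le 2C_0\min\{\rho_w(a,b),\rho_w(b,c)\}\le 2C_0^2\,e^{-\eps|(a|b)_w-(b|c)_w|}.$$
The difference $(a|b)_w-(b|c)_w$ is a $1$-Lipschitz function of $w$. At the vertex of $[a,c]$ at distance $t$ from $a$ it equals $t-(b|c)_a$. Finally, $\Delta_{a,b,c}$ is supported in the $R$-neighborhood of $[a,c]$. Therefore
$$\|\Delta_{a,b,c}\|_1\le 2C_0^2\,|B(1,R)|\,e^{\eps R}\sum_{t\in\Z}e^{-\eps|t-(b|c)_a|},$$
which is bounded independently of $a,b,c$.
\end{proof}

Now fix a coupling of two finitely generated groups $\Gamma$ and $\Lambda$. (If they are isomorphic, we treat them as distinct copies.) The product $\Gamma\times\Lambda$ acts on $\Omega$, and it acts on each of $\Gamma$ and $\Lambda$ by left translation through the corresponding factor. An {\bf equivariant} object is one that depends measurably on $\omega$ and commutes with these actions, as $f_\omega$ and $g_\omega$ do. We usually omit $\omega$ from the notation. The words `almost surely' (a.s.) mean `for $m$-a.e.\ $\omega$'.

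\begin{defn}
A {\bf field} on $G\in\{\Gamma,\Lambda\}$ is an equivariant function $W_\omega:G\to[0,\infty]$. Its {\bf mean} is
$$\E[W]=\int_{X_\Gamma}W_\omega(1)\,dm\ \text{ if }G=\Lambda,\qquad \E[W]=\int_{X_\Lambda}W_\omega(1)\,dm\ \text{ if }G=\Gamma .$$
\end{defn}

The integrand is invariant under the other group, so any fundamental domain of that group gives the same integral. Since $W_\omega(a)=W_{a^{-1}\omega}(1)$, we may replace $1$ by any fixed $a\in G$. A field of finite mean is a.s.\ finite at every vertex.

The next lemma is the mass transport principle (compare \cite{BLPS99}).

\begin{lem}\label{lem:mtp}
Let $G,H\in\{\Gamma,\Lambda\}$ and let $k:G\times H\to[0,\infty]$ be equivariant. Then the fields $a\mapsto\sum_b k(a,b)$ and $b\mapsto\sum_a k(a,b)$ have the same mean.
\end{lem}

\begin{proof}
If $G\ne H$, both means equal $\int_\Omega k_\omega(1,1)\,dm$, because the translates of each fundamental domain partition $\Omega$. If $G=H$, evaluate the field $a\mapsto k(a,ab)$ at $1$ and at $b^{-1}$. This shows that $k(1,b)$ and $k(b^{-1},1)$ have the same integral. Now sum over $b$.
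\end{proof}

\section{The Gromov Boundary}

\begin{thm}\label{thm:extend}
Let $(\Omega,m)$ be an integrable coupling of non-elementary hyperbolic groups $\Gamma$ and $\Lambda$. Then for a.e.\ $\omega$,
\begin{itemize}
\item $f_\omega$ and $g_\omega$ extend to continuous maps $\bar\Lambda\to\bar\Gamma$ and $\bar\Gamma\to\bar\Lambda$;
\item the extensions restrict to mutually inverse homeomorphisms between the boundaries.
\end{itemize}
The homeomorphism $\phi_\omega:\partial\Lambda\to\partial\Gamma$ depends measurably on $\omega$, and $\phi_{\gamma\lambda\omega}=\gamma\,\phi_\omega\lambda^{-1}$.
\end{thm}

The proof uses three lemmas. The first is Bowen's count \cite[Lemma 3.3]{Bow17}, stated for couplings. It does not require hyperbolicity.

\begin{defn}
Let $G,K\in\{\Gamma,\Lambda\}$. An {\bf integrable family} in $G$ is an equivariant family $(A_i)_{i\in K}$ of subsets of $G$ such that the field $i\mapsto|A_i|$ has finite mean. The {\bf $f$-flights} are the geodesics $[f(a),f(as)]$, indexed by $(a,s)\in\Lambda\times S_\Lambda$. The {\bf $g$-flights} are defined in the same way.
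\end{defn}

Integrability of the coupling says that, for each fixed generator $s$, the flights form an integrable family.

\begin{lem}\label{lem:count}
If $(A_i)$ is an integrable family, then the field $w\mapsto\#\{i:w\in A_i\}$ has finite mean. In particular, in an integrable coupling, a.s.\ each vertex lies on finitely many flights and the maps $f,g$ are finite-to-one.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:mtp} to $k(i,w)=1_{A_i}(w)$.
\end{proof}

\begin{remark}
The bound on the mean applies to a vertex fixed in advance. It gives no uniform bound at vertices chosen in terms of $\omega$. For instance, a point of the odometer $\Z_2^2$ partitions $\Z^2$ into nested dyadic squares, and these form a tree with leaf set $\Z^2$. Label the edge from a square to its parent by the quarter it occupies. Reading labels between leaves gives an injective integrable cocycle from $\Z^2$ to $\F_4$. Yet at least $2^n$ flights pass over the $n$-th ancestor of the origin. This example contradicts Proposition 3.5 and Theorem 1.1 of \cite{Bow17} as stated in the first arXiv version, and we do not use those statements.
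\end{remark}

For the rest of this section we assume the hypotheses of Theorem \ref{thm:extend}. Let $G,H\in\{\Gamma,\Lambda\}$. Call an equivariant map $u:G\to H$ {\bf tame} if a.s.\ the pairs $\{u(a),u(as)\}$, $(a,s)\in G\times S_G$, form a null family. By Lemma \ref{lem:count} and (\ref{eq:visual}), $f$ and $g$ are tame.

\begin{lem}\label{lem:null}
Let $u:G\to H$ be tame. Let $(A_i)_{i\in K}$ be an integrable family of connected subsets of $G$, with equivariantly chosen base points $a_i\in A_i$. Then a.s.\ the family $(u(A_i))_{i\in K}$ is null.
\end{lem}

\begin{proof}
For $w\in H$ let
$$k(i,w)=\sum_{(b,b')}\Delta_{u(a_i),u(b),u(b')}(w),$$
where the sum is over ordered pairs of adjacent vertices of $A_i$. Lemma \ref{lem:chi} gives $\sum_w k(i,w)\le C_1|S_G||A_i|$. By Lemma \ref{lem:mtp}, a.s.\ $\sum_i k(i,w)<\infty$ for every $w$.

Given $b\in A_i$, choose a simple path $a_i=b_0,\dots,b_n=b$ in $A_i$. Repeated use of (\ref{eq:triangle}) gives
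\begin{equation}\label{eq:fan}
\chi_{u(a_i),u(b)}(w)\le k(i,w)+\sum_{j<n}\chi_{u(b_j),u(b_{j+1})}(w).
\end{equation}
Fix $w$. By tameness and Lemma \ref{lem:chi}(2), only finitely many pairs of adjacent vertices $b',b''\in G$ have $\chi_{u(b'),u(b'')}(w)\ne0$. By Lemma \ref{lem:count}, these vertices belong to only finitely many $A_i$. So for all but finitely many $i$, the right side of (\ref{eq:fan}) is less than $1$ for every $b\in A_i$.

Given $\eta>0$, apply this to each $w$ in the finite set $F$ of Lemma \ref{lem:chi}(2). For all but finitely many $i$ we get $\rho(u(a_i),u(b))\le\eta$ for every $b\in A_i$.
\end{proof}

Apply the lemma to $g$ and the $f$-flights, each based at its starting point. This shows that $g\circ f$ is tame. By symmetry so is $f\circ g$. The next lemma then says that $f$ and $g$ are inverse to each other at infinity.

\begin{lem}\label{lem:displacement}
If $h:G\to G$ is tame, then a.s.\ the pairs $\{a,h(a)\}$, $a\in G$, form a null family.
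\end{lem}

\begin{proof}
By tameness, the field $n(w)=\sum_{a,s}\chi_{h(a),h(as)}(w)$ is a.s.\ finite. It need not have finite mean, so we introduce the weight $c(w)=1/(1+n(w))>0$. Define $V_a\in\ell^1(G)$ by
$$V_a(w)=c(w)\,\chi_{a,h(a)}(w).$$

\noindent{\bf Claim 1}. The field $a\mapsto\sum_{s\in S_G}\|V_a-V_{as}\|_1$ has finite mean $M$.

\begin{proof}[Proof of Claim 1]
Let $b=as$. Using (\ref{eq:triangle}) twice,
$$\chi_{a,h(a)}-\chi_{b,h(b)}\le\chi_{h(a),h(b)}+\chi_{a,b}+\Delta_{a,b,h(a)}+\Delta_{b,h(b),h(a)}.$$
The same holds with $a$ and $b$ exchanged. Since $c\le1$, Lemma \ref{lem:chi} gives
$$\|V_a-V_{as}\|_1\le 2|B(1,R)|+4C_1+\sum_w c(w)\chi_{h(a),h(as)}(w).$$
Sum over $s$. By Lemma \ref{lem:mtp} the last term contributes $\E[cn]$ to the mean, and $cn\le1$.
\end{proof}

\noindent{\bf Claim 2}. The field $a\mapsto\|V_a\|_1$ has finite mean.

\begin{proof}[Proof of Claim 2]
The group $G$ is non-amenable. Applying its isoperimetric inequality to level sets, we obtain a constant $\kappa$ such that
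\begin{equation}\label{eq:sobolev}
\sum_a F(a)\le\kappa\sum_{a,s}|F(a)-F(as)|
\end{equation}
for every nonnegative $F\in\ell^1(G)$. For $L>0$ let $V_a^L$ be the image of $V_a$ under the radial retraction of $\ell^1(G)$ onto its ball of radius $L$. This retraction is $2$-Lipschitz. Since $\|V_a^L\|_1\le L$, Lemma \ref{lem:mtp} shows that a.s.\ $a\mapsto V^L_a(w)$ is summable for every $w$. So (\ref{eq:sobolev}) applies to these functions. Using Lemma \ref{lem:mtp} on both sides of it gives
$$\E\bigl[\min\{L,\|V_a\|_1\}\bigr]=\E\bigl[\|V^L_a\|_1\bigr]\le\kappa\,\E\Bigl[\sum_s\|V^L_a-V^L_{as}\|_1\Bigr]\le2\kappa M.$$
Let $L\to\infty$.
\end{proof}

By Claim 2 and Lemma \ref{lem:mtp}, a.s.\ $c(w)\sum_a\chi_{a,h(a)}(w)<\infty$ for every $w$. Hence for each $w$ only finitely many $a$ have $\chi_{a,h(a)}(w)=1$. Lemma \ref{lem:chi}(2) finishes the proof.
\end{proof}

\begin{prop}\label{prop:continuity}
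For a.e.\ $\omega$ the following holds. If $(a_k)$ and $(b_k)$ are sequences in $\Lambda$ converging to the same point of $\partial\Lambda$, then $\rho(f(a_k),f(b_k))\to0$.
\end{prop}

\begin{proof}
We first surround each vertex of $\Lambda$ by a ball whose size reflects the number of flights nearby. Let $N(y)$ be the number of $g$-flights containing $y\in\Lambda$. Put $D=|S_\Lambda|+1$, so that $|B(z,r)|\le D^r$ for all $r\ge0$. Define
$$W(z)=1+\sum_{y\in\Lambda}N(y)D^{-2d(y,z)},\qquad B_z=B(z,\log_DW(z)).$$
The field $N$ has finite mean and $\sum_yD^{-2|y|}\le2$, so $W$ has finite mean. Since $|B_z|\le W(z)$, the balls $B_z$ form an integrable family of connected sets, with base points $z$. At most $D^{2r}W(z)$ of the $g$-flights meet $B(z,r)$. Comparing $W(z)$ with $D^r$, we see that for all $z\in\Lambda$ and $r\ge0$,
\begin{equation}\label{eq:dichotomy}
B(z,r)\subset B_z\quad\text{or}\quad\text{at most $D^{3r}$ of the $g$-flights meet $B(z,r)$.}
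\end{equation}

By Lemmas \ref{lem:null} and \ref{lem:displacement}, for a.e.\ $\omega$ the following families are null:
\begin{itemize}
\item in $\Lambda$, the images under $g$ of the $f$-flights, and the pairs $\{a,gf(a)\}$;
\item in $\Gamma$, the images under $f$ of the $g$-flights, the sets $f(B_z)$, and the pairs $\{v,fg(v)\}$.
\end{itemize}
Fix such an $\omega$. The rest of the argument is deterministic.

Let $a_k,b_k\to\xi\in\partial\Lambda$. We may assume $a_k\ne b_k$. By (\ref{eq:visual}) the geodesics $[a_k,b_k]$ leave every finite set and converge uniformly to $\xi$. Let $P_k$ be the path in $\Gamma$ from $f(a_k)$ to $f(b_k)$ formed by the $f$-flights of the successive edges of $[a_k,b_k]$. Our aim is to cover $P_k$ by balls with small total radius.

\medskip
\noindent{\bf Claim 1}. The sets $g(P_k)$ converge uniformly to $\xi$.

\begin{proof}[Proof of Claim 1]
If $v\in P_k$ then $v\in[f(a),f(as)]$ for some $a\in[a_k,b_k]$ and $s\in S_\Lambda$. So
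$$\rho(g(v),\xi)\le\diam g\bigl([f(a),f(as)]\bigr)+\rho(gf(a),a)+\rho(a,\xi).$$
Each term tends to $0$ uniformly as $k\to\infty$.
\end{proof}

For integers $t\ge0$ put
$$r_t=\eps^{-1}\log\bigl(4C_0^2(t+1)^2\bigr),\qquad \tau_t=C_0e^{-\eps(t-1)}.$$
For $z\in\Lambda$, let $E_t(z)$ be the set of $u\in\Gamma$ with $|u|=t$ such that one of the flights $[g(u),g(us)]$, $s\in S_\Gamma$, meets $B(z,r_t)$. Let $U(u)$ be the closed $\rho$-ball with center $u$ and radius $\tau_{|u|}$. Fix a geodesic ray from $g(1)$ to $\xi$.

\medskip
\noindent{\bf Claim 2}. Let $z$ lie on this ray. For all large $k$ and every $v\in P_k$, there is $u\in\bigcup_tE_t(z)$ such that $U(u)$ contains $v$ and all its neighbors.

\begin{proof}[Proof of Claim 2]
By (\ref{eq:visual}), $\rho_z(g(1),\xi)\ge1/C_0$. So by Claim 1, for large $k$ we have $\rho_z(g(1),g(v))\ge1/(2C_0)$ for all $v\in P_k$. Let $1=v_0,\dots,v_n=v$ be a geodesic in $\Gamma$. Then
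$$\sum_{t<n}\rho_z(g(v_t),g(v_{t+1}))\ge\frac1{2C_0}>\sum_{t\ge0}\frac1{4C_0(t+1)^2}.$$
Hence $\rho_z(g(v_t),g(v_{t+1}))>1/(4C_0(t+1)^2)$ for some $t$. By (\ref{eq:visual}) the flight $[g(v_t),g(v_{t+1})]$ meets $B(z,r_t)$, so $u=v_t$ belongs to $E_t(z)$. If $d(v,v')\le1$ then $(u|v')_1\ge t-1$, and therefore $\rho(u,v')\le\tau_t$.
\end{proof}

Let $\eta>0$. The numbers $D^{3r_t}\ge1$ grow polynomially in $t$, while $\tau_t$ decays exponentially. So we can choose $T$ such that
$$\sum_{t\ge T}D^{3r_t}\tau_t<\eta$$
and such that, whenever $|u|\ge T$ and $s\in S_\Gamma$,
$$\rho(u,fg(u))<\eta,\qquad\diam f\bigl([g(u),g(us)]\bigr)<\eta .$$
Next choose $z$ so far along the ray that $\diam f(B_z)<\eta$ and $E_t(z)=\emptyset$ for all $t<T$. The second condition can be met because it involves only finitely many flights.

For each $t\ge T$ apply (\ref{eq:dichotomy}) with $r=r_t$. Suppose first that $B(z,r_t)\subset B_z$, and let $u\in E_t(z)$. A flight starting at $g(u)$ contains a point $y\in B_z$, so
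$$\rho(u,f(z))\le\rho(u,fg(u))+\rho(fg(u),f(y))+\rho(f(y),f(z))<3\eta.$$
Thus $U(u)$ lies in the ball of radius $4\eta$ about $f(z)$. For every other $t\ge T$ we have $|E_t(z)|\le D^{3r_t}$. The radii of all the balls $U(u)$ arising from these values of $t$ add up to less than $\eta$.

By Claim 2 we now have countably many balls, of total radius less than $5\eta$, such that for large $k$ every edge of $P_k$ has both endpoints in one of them. The function $\rho(f(a_k),\cdot)$ maps each ball into an interval of length twice its radius. Since $P_k$ is a path, these intervals cover $[0,\rho(f(a_k),f(b_k))]$. Hence $\rho(f(a_k),f(b_k))\le10\eta$ for all large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extend}]
Fix a typical $\omega$ and let $a_k\in\Lambda$ converge to $\xi\in\partial\Lambda$. By Proposition \ref{prop:continuity} and compactness of $\bar\Gamma$, the sequence $f(a_k)$ has a limit $\phi(\xi)$ which depends only on $\xi$. This limit lies in $\partial\Gamma$ because $f$ is finite-to-one. To see that the extension is continuous, let $\xi_k\to\xi$ in $\partial\Lambda$. Choose $a_k\in\Lambda$ with $\rho(a_k,\xi_k)<1/k$ and $\rho(f(a_k),\phi(\xi_k))<1/k$. Then $a_k\to\xi$, so $\phi(\xi_k)\to\phi(\xi)$.

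By symmetry $g$ extends continuously, with boundary map $\phi'$. If $a_k\to\xi$ then Lemma \ref{lem:displacement} gives
$$\phi'\phi(\xi)=\lim gf(a_k)=\lim a_k=\xi.$$
Similarly $\phi\phi'$ is the identity. Measurability and equivariance pass from $f_\omega$ to its pointwise limit $\phi_\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Finiteness and amenability are ME invariants. So if one of the groups is elementary, then both are finite or both are two-ended, and the conclusion is clear. Otherwise apply Theorem \ref{thm:extend}.
\end{proof}

\section{Convergence Actions}

In this section $\Gamma$ is non-elementary hyperbolic, $\Lambda$ is any finitely generated group and $(\Omega,m)$ is an integrable coupling. An element $\gamma\in\Gamma$ of infinite order has attracting and repelling fixed points $\gamma^+,\gamma^-\in\partial\Gamma$. We use two standard facts: such points are dense, and two elements of infinite order which share one fixed point share both.

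\begin{lem}\label{lem:rep}
There are a homomorphism $\sigma:\Lambda\to\Homeo(\partial\Gamma)$ and a measurable map $\Psi:\Omega\to\Homeo(\partial\Gamma)$ such that for all $\gamma\in\Gamma$, $\lambda\in\Lambda$ and a.e.\ $\omega$,
$$\Psi(\gamma\lambda\omega)=\gamma\,\Psi(\omega)\,\sigma(\lambda)^{-1}.$$
\end{lem}

\begin{proof}
The maps $F_{\omega,\omega'}=f_\omega\circ g_{\omega'}:\Gamma\to\Gamma$ satisfy
$$F_{\lambda\omega,\lambda\omega'}=F_{\omega,\omega'},\qquad F_{\gamma\omega,\gamma'\omega'}(\gamma'v)=\gamma F_{\omega,\omega'}(v).$$
The quotient of $\Omega\times\Omega$ by the diagonal action of $\Lambda$ is a coupling of $\Gamma$ with itself. Its fundamental domains are the images of $X_\Gamma\times X_\Lambda$ and $X_\Lambda\times X_\Gamma$, and its two maps are $F_{\omega,\omega'}$ and $F_{\omega',\omega}$. By the triangle inequality there is $C$ with $\int_{X_\Gamma}|f_\omega(\lambda)|\,dm\le C|\lambda|$ for all $\lambda$. So for $s\in S_\Gamma$,
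$$\int_{X_\Lambda}\int_{X_\Gamma}|F_{\omega,\omega'}(s)|\,dm(\omega)\,dm(\omega')\le C\int_{X_\Lambda}|g_{\omega'}(s)|\,dm(\omega')<\infty .$$
This coupling is therefore integrable. By Theorem \ref{thm:extend}, a.e.\ $F_{\omega,\omega'}$ extends continuously to $\bar\Gamma$, with boundary map $\Phi(\omega,\omega')\in\Homeo(\partial\Gamma)$.

\medskip
\noindent{\bf Claim 1}. $\Phi(\omega,\omega')\Phi(\omega',\omega'')=\Phi(\omega,\omega'')$ for a.e.\ $(\omega,\omega',\omega'')$.

\begin{proof}[Proof of Claim 1]
For $v\in\Gamma$ let $\ell(v)=d\bigl(F_{\omega,\omega'}F_{\omega',\omega''}(v),F_{\omega,\omega''}(v)\bigr)$. As a function on $\Omega^3$, it is invariant under the diagonal action of $\Lambda$ and under the actions of $\Gamma$ on the first and on the second coordinate. The quotient by these three actions has finite measure, since $X_\Gamma\times X_\Gamma\times X_\Lambda$ is a fundamental domain. The action of $\Gamma$ on the third coordinate preserves this measure, and $\ell(v)$ is obtained from $\ell(1)$ by replacing $\omega''$ with $v^{-1}\omega''$.

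By Poincar\'e recurrence, a.s.\ $\liminf_{n\to+\infty}\ell(\gamma^n)<\infty$ for every $\gamma$ of infinite order. So the two homeomorphisms agree at every $\gamma^+$, and hence everywhere.
\end{proof}

By Fubini's theorem we can fix $\omega''$ so that $\Psi(\omega)=\Phi(\omega,\omega'')$ satisfies $\Phi(\omega,\omega')=\Psi(\omega)\Psi(\omega')^{-1}$ a.e. Also $\Psi(\gamma\omega)=\gamma\Psi(\omega)$. The $\Lambda$-invariance of $\Phi$ gives
$$\Psi(\lambda\omega)^{-1}\Psi(\omega)=\Psi(\lambda\omega')^{-1}\Psi(\omega')$$
for a.e.\ $(\omega,\omega')$. So the left side is a.e.\ equal to a constant $\sigma(\lambda)$. Computing $\Psi(\lambda\lambda'\omega)$ in two ways shows that $\sigma$ is a homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convergence}]
We show that $\sigma$ is the required action. Let $K$ be a compact set of triples of distinct points. Choose a compact set of triples $K'$ such that
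$$X'=\{\omega\in X_\Gamma:\Psi(\omega)K\subset K'\}$$
has measure at least $\frac23m(X_\Gamma)$. The action of $\Gamma$ on $\partial\Gamma$ is a convergence action, so $A=\{\gamma:\gamma K'\cap K'\ne\emptyset\}$ is finite.

Suppose that $x$ and $\sigma(\lambda)x$ both lie in $K$. The map $\omega\mapsto\omega^\lambda=f_\omega(\lambda)^{-1}\lambda^{-1}\omega$ is a measure-preserving bijection of $X_\Gamma$. So $\omega$ and $\omega^\lambda$ both lie in $X'$ for a set of $\omega$ of measure at least $\frac13m(X_\Gamma)$. For these $\omega$,
$$f_\omega(\lambda)\Psi(\omega^\lambda)x=\Psi(\omega)\sigma(\lambda)x,$$
which implies $f_\omega(\lambda)\in A$. If infinitely many $\lambda$ satisfied $\sigma(\lambda)K\cap K\ne\emptyset$, then $f_\omega^{-1}(A)$ would be infinite on a set of positive measure. This contradicts Lemma \ref{lem:count}. So $\sigma$ is a convergence action.

Now let $Z\subset\partial\Gamma$ be nonempty, closed and $\sigma(\Lambda)$-invariant. The map $\omega\mapsto\Psi(\omega)Z$ is $\Lambda$-invariant and $\Gamma$-equivariant. It therefore sends $m|_{X_\Lambda}$ to a finite $\Gamma$-invariant measure on the space of nonempty closed subsets of $\partial\Gamma$. By Poincar\'e recurrence, a typical set $Z'$ is a limit point of $(\gamma^nZ')_{n\ge1}$ for every $\gamma$ of infinite order. If $\gamma^-\notin Z'$ then $\gamma^nZ'\to\{\gamma^+\}$, so $Z'=\{\gamma^+\}$. If $Z'$ were a proper subset, its complement would contain two distinct points $\gamma_1^-,\gamma_2^-$. This would give $\gamma_1^+=\gamma_2^+$, which is impossible. So $Z'=\partial\Gamma$, and hence $Z=\partial\Gamma$.
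\end{proof}

\section{Conformal Dimension}

Let $\Gamma$ be a non-elementary hyperbolic group. Every vertex is within bounded distance of a geodesic ray from $1$. So there are a constant $L_0$ and a map $\pi:\Gamma\to\partial\Gamma$ with $\rho(v,\pi v)\le L_0e^{-\eps|v|}$. For $L>0$, let $O_L(v)$ be the closed $\rho$-ball in $\partial\Gamma$ with center $\pi v$ and radius $Le^{-\eps|v|}$. The following estimate is well known (see \cite{BP03}).

\begin{lem}\label{lem:weights}
If $q>\Confdim\partial\Gamma$, then there is a metric $\theta$ on $\partial\Gamma$, inducing its topology, such that for every $L>0$ the numbers $\delta_L(v)=\diam_\theta O_L(v)$ are positive and $\sum_{v\in\Gamma}\delta_L(v)^q<\infty$.
\end{lem}

\begin{proof}
Choose $\theta$ quasisymmetric to $\rho|_{\partial\Gamma}$ and Ahlfors $Q$-regular for some $Q<q$, with regular measure $\nu$. Positivity holds because $\partial\Gamma$ is perfect. By quasisymmetry, $O_L(v)$ contains a $\theta$-ball of radius comparable to $\delta_L(v)$. Hence $\delta_L(v)^Q\le C\nu(O_L(v))$.

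If $|v|=|v'|$ and $O_L(v)$ meets $O_L(v')$, then (\ref{eq:visual}) bounds $d(v,v')$ in terms of $L$. So $\sum_{|v|=n}\delta_L(v)^Q$ is bounded independently of $n$. Quasisymmetric maps of bounded uniformly perfect spaces are H\"older \cite[Corollary 11.5]{Hei01}, so $\max_{|v|=n}\delta_L(v)$ decays exponentially in $n$. Since $q>Q$, the series converges.
\end{proof}

We will use two published results.
\begin{itemize}
\item Let $H$ be a one-ended hyperbolic group. Then $\Confdim\partial H$ is the infimum of those $q\ge1$ for which the continuous functions $F$ on $\bar H$ with $\sum_{a\in H,\,s\in S_H}|F(a)-F(as)|^q<\infty$ separate the points of $\partial H$ \cite[Theorem 3.8]{BK15}.
\item Write a hyperbolic group which is not virtually free as a finite graph of groups with finite edge groups and finite or one-ended vertex groups. Then its conformal dimension is the largest conformal dimension of a one-ended vertex group \cite{CM22}. In particular it is at least $1$.
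\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:confdim}]
A hyperbolic group is virtually free exactly when its boundary is totally disconnected, and its conformal dimension is then $0$. By Theorem \ref{thm:main} we may assume that neither $\Gamma$ nor $\Lambda$ is virtually free. Let $H\le\Lambda$ be a one-ended vertex group with $\Confdim\partial H=\Confdim\partial\Lambda$. It is quasiconvex, so $\bar H$ embeds in $\bar\Lambda$. We may assume $S_H\subset S_\Lambda$.

Let $q>\Confdim\partial\Gamma$, take $\theta$ from Lemma \ref{lem:weights} and put $L=C_0+2L_0$. Given $x,y\in\Gamma$, let $v$ be a vertex of $[x,y]$ nearest to $1$. By (\ref{eq:visual}), $\pi x$ and $\pi y$ lie in $O_L(v)$, so $\theta(\pi x,\pi y)\le\delta_L(v)$. If $N(v)$ denotes the number of $f$-flights containing $v$, it follows that
$$\sum_{a\in\Lambda,\,s\in S_\Lambda}\theta\bigl(\pi f(a),\pi f(as)\bigr)^q\le\sum_{v\in\Gamma}N(v)\,\delta_L(v)^q .$$
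The integral of the right side over $X_\Lambda$ is $\E[N]\sum_v\delta_L(v)^q$, which is finite by Lemma \ref{lem:count}.

Fix an $\omega$ for which the right side is finite and Theorem \ref{thm:extend} holds. For each $\zeta\in\partial\Gamma$, the function $a\mapsto\theta(\zeta,\pi f(a))$ on $H$ has $q$-summable differences. It extends continuously to $\partial H$ by $\xi\mapsto\theta(\zeta,\phi_\omega(\xi))$. These extensions separate points because $\phi_\omega$ is injective. So $\Confdim\partial H\le q$. This proves $\Confdim\partial\Lambda\le\Confdim\partial\Gamma$, and the reverse inequality follows by symmetry.
\end{proof}

As in \cite{DKLT}, the proof of Theorem \ref{thm:threshold} starts from a theorem of Hume and Mackay \cite[Proposition 5.1]{HM20}: a connected graph which is not hyperbolic contains arbitrarily long $18$-bi-Lipschitz embedded cycles. Claim 1 below is essentially the argument of \cite{DKLT}. The improvement comes from the count in Claim 2.

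\begin{proof}[Proof of Theorem \ref{thm:threshold}]
The hypotheses give a constant $K$ such that a.s.\ $f$ is $K$-Lipschitz and $d(a,gf(a))\le K$ for all $a\in\Lambda$. The second bound holds because, for $\omega\in X_\Gamma$, the element $g_\omega f_\omega(1)=g_\omega(1)$ lies in a fixed finite set. In particular the fibers of $f$ have at most $|B(1,K)|$ elements. Fix $q$ with $\max\{1,\Confdim\partial\Gamma\}<q<p$.

Suppose $\Lambda$ is not hyperbolic, and let $Y\subset\Lambda$ be an $18$-bi-Lipschitz embedded cycle of large length $n$. Constants below do not depend on $n$ or $\omega$. Say that $w\in\Gamma$ is {\bf spanned} by $a\in\Lambda$ if $w\in[f(y),f(y')]$ for some $y,y'\in aY$ with $f(y)\ne f(y')$. Let $\ell(w)=\max_{s\in S_\Gamma}d(g(w),g(ws))$.

\medskip
\noindent{\bf Claim 1}. There is $c_1>0$ such that every $a\in\Lambda$ spans a vertex $w$ with $\ell(w)\ge c_1n/\log n$.

\begin{proof}[Proof of Claim 1]
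Cut $aY$ at three vertices into arcs of length at least $\lfloor n/3\rfloor$. The images of these vertices are the corners of a geodesic triangle in $\Gamma$, and some point is within bounded distance of all three sides. Each side lies within $O(\log n)$ of the image of the corresponding arc \cite[III.H.1.6]{BH99}. So there are three vertices, one on each arc, whose images are within $O(\log n)$ of each other. Two of them, $y$ and $y'$, are at least $n/4$ apart along the cycle. Then
$$d(gf(y),gf(y'))\ge n/72-2K,$$
while $[f(y),f(y')]$ has length $O(\log n)$. Some vertex of this geodesic has the required property.
\end{proof}

\noindent{\bf Claim 2}. There is $C_2$ such that each $w\in\Gamma$ is spanned by at most $C_2n^q$ elements of $\Lambda$.

\begin{proof}[Proof of Claim 2]
Take $\theta$ from Lemma \ref{lem:weights} and put $L=L_0+(C_0+L_0)e^{\eps K}$. If $d(v,v')\le K$ then $\pi v'\in O_L(v)$, so $\theta(\pi v,\pi v')\le\delta_L(v)$.

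We first check that there is $c_2>0$ such that $\sum_j\delta_L(v_j)\ge c_2$ for every sequence $v_0,\dots,v_l$ in $\Gamma$ with steps of length at most $K$, $v_0\ne v_l$ and $1\in[v_0,v_l]$. By (\ref{eq:visual}), $\rho(v_0,v_l)\ge1/C_0$. Choose $R'$ with $L_0e^{-\eps R'}\le1/(4C_0)$. If $v_0$ or $v_l$ lies in $B(1,R')$, use that $\delta_L$ is positive on this finite set. Otherwise $\rho(\pi v_0,\pi v_l)\ge1/(2C_0)$. By compactness $\theta(\pi v_0,\pi v_l)$ is then bounded below, and the triangle inequality for $\theta$ gives the assertion.

Thus if $a$ spans $w$ we have $\sum_{y\in Y}\delta_L(w^{-1}f(ay))\ge c_2$. By H\"older's inequality,
$$\sum_{y\in Y}\delta_L(w^{-1}f(ay))^q\ge c_2^q\,n^{1-q}.$$
The sum of the left side over all $a\in\Lambda$ is
$$n\sum_{\lambda\in\Lambda}\delta_L(w^{-1}f(\lambda))^q\le n\,|B(1,K)|\sum_{v\in\Gamma}\delta_L(v)^q .$$
The last series converges, and the claim follows.
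\end{proof}

Let $k(a,w)=1$ if $a$ spans $w$ and $\ell(w)\ge c_1n/\log n$, and let $k(a,w)=0$ otherwise. Lemma \ref{lem:mtp}, the two claims and Markov's inequality give
\begin{align*}
m(X_\Gamma)&\le C_2n^q\,m\{\omega\in X_\Lambda:\ell_\omega(1)\ge c_1n/\log n\}\\
&\le C_2n^q\Bigl(\frac{\log n}{c_1n}\Bigr)^p\,\E[\ell^p].
\end{align*}
Since $g$ is $L^p$ and $p>q$, the right side tends to $0$ as $n\to\infty$. This contradiction shows that $\Lambda$ is hyperbolic.
\end{proof}

\begin{thebibliography}{BLPS99}

\bibitem[BFS13a]{BFS13a} U. Bader, A. Furman and R. Sauer. Efficient subdivision in hyperbolic groups and applications. {\em Groups Geom. Dyn.} 7 (2013).

\bibitem[BFS13b]{BFS13b} U. Bader, A. Furman and R. Sauer. Integrable measure equivalence and rigidity of hyperbolic lattices. {\em Invent. Math.} 194 (2013).

\bibitem[BE12]{BE12} I. Benjamini and R. Eldan. Convex hulls in the hyperbolic space. {\em Geom. Dedicata} 160 (2012).

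\bibitem[BLPS99]{BLPS99} I. Benjamini, R. Lyons, Y. Peres and O. Schramm. Group-invariant percolation on graphs. {\em Geom. Funct. Anal.} 9 (1999).

\bibitem[BM91]{BM91} M. Bestvina and G. Mess. The boundary of negatively curved groups. {\em J. Amer. Math. Soc.} 4 (1991).

\bibitem[BK15]{BK15} M. Bourdon and B. Kleiner. Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces. {\em Groups Geom. Dyn.} 9 (2015).

\bibitem[BP03]{BP03} M. Bourdon and H. Pajot. Cohomologie $\ell_p$ et espaces de Besov. {\em J. Reine Angew. Math.} 558 (2003).

\bibitem[Bow98]{Bow98} B. H. Bowditch. Cut points and canonical splittings of hyperbolic groups. {\em Acta Math.} 180 (1998).

\bibitem[Bow17]{Bow17} L. Bowen. Integrable orbit equivalence rigidity for free groups. {\em Israel J. Math.} 221 (2017). Numbering refers to arXiv:1601.00023v1.

\bibitem[BH99]{BH99} M. R. Bridson and A. Haefliger. {\em Metric spaces of non-positive curvature}. Springer, 1999.

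\bibitem[CM22]{CM22} M. Carrasco and J. M. Mackay. Conformal dimension of hyperbolic groups that split over elementary subgroups. {\em Invent. Math.} 227 (2022).

\bibitem[Das]{Das} K. Das. Invariance of non-vanishing of first $l^p$-cohomology under $L^q$-measure equivalence. arXiv:1810.05991.

\bibitem[DKLT]{DKLT} T. Delabie, J. Koivisto, F. Le Ma\^itre and R. Tessera. On the stability of hyperbolicity under quantitative measure equivalence. arXiv:2411.10250.

\bibitem[Fur99]{Fur99} A. Furman. Gromov's measure equivalence and rigidity of higher rank lattices. {\em Ann. of Math.} 150 (1999).

\bibitem[Gab05]{Gab05} D. Gaboriau. Examples of groups that are measure equivalent to the free group. {\em Ergodic Theory Dynam. Systems} 25 (2005).

\bibitem[Gro93]{Gro93} M. Gromov. Asymptotic invariants of infinite groups. In {\em Geometric group theory, Vol. 2}, London Math. Soc. Lecture Note Ser. 182, 1993.

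\bibitem[Hei01]{Hei01} J. Heinonen. {\em Lectures on analysis on metric spaces}. Springer, 2001.

\bibitem[HM20]{HM20} D. Hume and J. M. Mackay. Poorly connected groups. {\em Proc. Amer. Math. Soc.} 148 (2020).

\bibitem[Min01]{Min01} I. Mineyev. Straightening and bounded cohomology of hyperbolic groups. {\em Geom. Funct. Anal.} 11 (2001).

\bibitem[Sha00]{Sha00} Y. Shalom. Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group. {\em Ann. of Math.} 152 (2000).

\bibitem[V\"ai05]{Vai05} J. V\"ais\"al\"a. Gromov hyperbolic spaces. {\em Expo. Math.} 23 (2005).

\end{thebibliography}

\end{document}
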